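\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\e}{\epsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\cost}{cost}

\title{An Optimal R\"odl Theorem for Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A theorem of R\"odl says that a graph with no induced copy of a fixed graph has a vertex set of linear size whose density is close to $0$ or to $1$. Amir, Shapira and Tyomkyn showed that in $3$-uniform hypergraphs the correct size of such a set is $\log n$, and left higher uniformities open. We settle the problem for every $k$: an $n$-vertex $k$-uniform hypergraph with no induced copy of a fixed $F$ has a set of $\Omega((\log n)^{1/(k-2)})$ vertices of density at most $\e$ or at least $1-\e$. For almost every $F$ this is best possible up to the constant.

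We also show that such a hypergraph has a complete or empty $k$-partite subgraph with parts of size $(\log n)^{1/(k-1)+\delta}$, where $\delta=\delta(F)>0$. This extends the Erd\H{o}s--Hajnal-type theorem of Conlon, Fox and Sudakov from $k=3$ to all uniformities. The same $\delta$ works for any fixed number of parts. Both proofs replace hypergraph regularity by a sequence of random perturbations, controlled by an entropy potential.
\end{abstract}

\section{Introduction}\label{sec:intro}

Forbidding a single induced subgraph forces a graph to contain homogeneous pieces that are far larger than those of a random graph. Erd\H{o}s and Hajnal~\cite{EH} conjectured that such a graph even has a clique or an independent set of polynomial size, and two relaxations of this statement have become basic tools. R\"odl~\cite{Rodl} proved that there is a set of linear size whose density is at most $\e$ or at least $1-\e$. Erd\H{o}s, Hajnal and Pach~\cite{EHP} proved that there are two disjoint sets of polynomial size with all or none of the edges between them.

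This paper is about the analogues of these two theorems for $k$-uniform hypergraphs ($k$-graphs for short). A vertex set $S$ in a $k$-graph is \emph{$\e$-homogeneous} if it spans at most $\e\binom{|S|}{k}$ or at least $(1-\e)\binom{|S|}{k}$ edges. Given disjoint vertex sets $S_1,\ldots,S_\ell$, a $k$-subset of their union is \emph{crossing} if it meets each of them at most once. The tuple $(S_1,\ldots,S_\ell)$ is \emph{homogeneous} if the crossing $k$-sets are all edges or all non-edges. We study the following two functions.

\begin{definition}\label{def:main}
Let $F$ be a $k$-graph on at least $k$ vertices, let $\e>0$ and let $\ell\ge k$. Let $A(n,F,\e)$ be the largest $t$ such that every $n$-vertex $k$-graph with no induced copy of $F$ has an $\e$-homogeneous set of at least $t$ vertices. Let $B(n,F,\ell)$ be the largest $t$ such that every such $k$-graph has a homogeneous $\ell$-tuple of sets of size $t$.
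\end{definition}

It is instructive to first see what happens when nothing is forbidden. In a random $k$-graph, both kinds of structures have size $O((\log n)^{1/(k-1)})$ whenever $\e<1/2$. Conversely, every $k$-graph has a homogeneous $k$-tuple of this size by a theorem of Erd\H{o}s~\cite{Erdos}. The same is true of homogeneous $\ell$-tuples, and hence of $\e$-homogeneous sets. For $k=3$ this was shown by Conlon, Fox and Sudakov~\cite{CFS-mono}. For general $k$ it follows from Ramsey's theorem and a recent theorem of Mubayi~\cite{Mubayi}, by which a positive density of copies of a fixed $k$-graph forces a blow-up of it with parts of size $\Omega((\log n)^{1/(k-1)})$.\footnote{For graphs this is Nikiforov's theorem~\cite{Nikiforov}. See~\cite{FWZ,GHW} for recent work on its quantitative aspects.}

The question is therefore whether forbidding $F$ raises the exponent $1/(k-1)$, and by how much. To the best of our knowledge, for $k\ge4$ and general $F$ no larger exponent was known for either function.

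\subsection{A tight bound for almost homogeneous sets}\label{subsec:intro-A}

R\"odl~\cite{Rodl} already observed that his theorem does not extend to $3$-graphs, where one cannot in general find $\e$-homogeneous sets of more than logarithmic size. Amir, Shapira and Tyomkyn~\cite{AST} proved the matching lower bound $A(n,F,\e)=\Omega(\log n)$ for every $3$-graph $F$, and left open the case $k\ge4$. Our first theorem resolves it.

\begin{theo}\label{theo:A}
For every $k\ge3$, every $k$-graph $F$ and every $\e>0$ there is $c>0$ such that, for all large enough $n$,
$$A(n,F,\e)\ge c(\log n)^{1/(k-2)}\;.$$
\end{theo}

The exponent cannot be improved, as shown by a standard parity construction in the spirit of R\"odl's example (see~\cite{AST}). We claim no novelty for it, and include the short proof only to keep the paper self-contained.

\begin{prop}\label{prop:UB}
Let $k\ge3$, $\ell\ge k$ and $0<\e<1/2$. If some $k+1$ vertices of the $k$-graph $F$ span an odd number of edges, then $A(n,F,\e)$ and $B(n,F,\ell)$ are both $O((\log n)^{1/(k-2)})$.
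\end{prop}

The parity condition holds for all but a $o(1)$-fraction of the $k$-graphs on $h$ vertices as $h\to\infty$. We thus obtain the exact order of magnitude.

\begin{coro}
For every $k\ge3$, almost every $k$-graph $F$ and every $0<\e<1/2$ we have
$$A(n,F,\e)=\Theta\big((\log n)^{1/(k-2)}\big)\;.$$
\end{coro}

\subsection{An Erd\H{o}s--Hajnal-type theorem for all uniformities}\label{subsec:intro-B}

We now turn to structures with no exceptional $k$-sets. R\"odl and Schacht~\cite{RS} proved that $B(n,F,3)/\sqrt{\log n}\to\infty$ for every $3$-graph $F$. Conlon, Fox and Sudakov~\cite{CFS-EH} strengthened this to $B(n,F,3)\ge(\log n)^{1/2+\delta(F)}$. Their argument is specific to $3$-graphs, and the corresponding statement for $k\ge4$ remained open. Our second theorem proves it, for any number of parts.

\begin{theo}\label{theo:B}
Let $\ell\ge k\ge3$, let $F$ be a $k$-graph on $h\ge k$ vertices, and put $d=\binom{h-1}{k-1}$. There is $c>0$ such that, for all large enough $n$,
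$$B(n,F,\ell)\ge c\Big(\frac{\log n}{\log\log n}\Big)^{1/\left(k-1-\frac{1}{d+1}\right)}\;.$$
In particular, $B(n,F,\ell)\ge(\log n)^{1/(k-1)+\delta}$ for all large $n$, with $\delta>0$ depending only on $F$.
\end{theo}

Unlike Theorem~\ref{theo:A}, this bound is not matched by Proposition~\ref{prop:UB}. We do not determine the best exponent for $B$.

The same proof gives a power saving in the exponent of an off-diagonal Ramsey number. Call a $k$-graph \emph{$d$-degenerate} if its vertices can be ordered so that each is the first vertex of at most $d$ edges. Let $K_\ell^{(k)}[t]$ be the $k$-graph formed by the crossing $k$-sets of $\ell$ disjoint sets of size $t$.

\begin{theo}\label{theo:Ramsey}
Let $\ell\ge k\ge3$ and $d\ge1$, and let $F$ be a $d$-degenerate $k$-graph with at least one edge. There is $C>0$ such that, for all large enough $t$,
$$r\big(F,K_\ell^{(k)}[t]\big)\le\exp\big(Ct^{k-1-\frac1{d+1}}\log t\big)\;.$$
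\end{theo}

\subsection{An analogy with regular approximation}\label{subsec:intro-method}

We do not use any hypergraph regularity lemma. The use of entropy in the proofs is suggested by the upper bound for the sparse regular approximation lemma of Moshkovitz and Shapira~\cite{MS}. They avoid the cost of full regularity by allowing the graph to be altered. They iterate a cheap, weak form of regularity under an entropy potential, a device introduced to this area by Fox~\cite{Fox}. A random perturbation then makes the partition regular, at a price proportional to the density of the graph.

Our proofs have analogous ingredients, although we use no theorem of~\cite{MS}. Since we are looking for a subgraph of the given $k$-graph, we may not alter its edges, so we alter a \emph{sample} of its vertices instead. Our perturbation lemma (Lemma~\ref{lemma:perturb}) resamples $m$ lists of $s$ vertices each, so that a given labeling of their crossing $j$-sets becomes constant. It preserves the distribution of a random transversal, and it loses only $O(s^j)$ in entropy. Iterating it with $j=k-1$ makes the sample almost homogeneous, which gives Theorem~\ref{theo:A}. One more application, with $j=k$, removes the exceptional $k$-sets. These are sparse, say of density $\rho$, so the price is $O(\rho\log(1/\rho)s^k)$ rather than $O(s^k)$. This saving gives Theorem~\ref{theo:B}.

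Several other ideas below have precedents. Replacing a set of vertices by clones of one of them is reminiscent of Zykov's symmetrization~\cite{Zykov}, and conditionally independent resampling is familiar from entropy proofs of homomorphism inequalities, as in~\cite{KR}. The principle that a failed embedding of $F$ exposes a sparse or dense region described by sets of smaller uniformity is used for $k=3$ in~\cite{CFS-EH}. Finally, a single application of Lemma~\ref{lemma:perturb} with $j=k$ recovers Mubayi's theorem~\cite{Mubayi}, and we claim no novelty for that special case. For our results it is essential that the lemma preserves distributions and that its price is additive, so that it can be applied an unbounded number of times.

\subsection{Paper organization}

Section~\ref{sec:Pert} introduces the potential function and proves the perturbation lemma. Section~\ref{sec:A} contains the iterative argument and the proof of Theorem~\ref{theo:A}. Theorems~\ref{theo:B} and~\ref{theo:Ramsey} are proved in Section~\ref{sec:B}, and Proposition~\ref{prop:UB} in Section~\ref{sec:UB}.

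\section{From Labelings to Constant Labelings}\label{sec:Pert}

The results of this section concern random samples of vertices and do not involve a hypergraph.

\subsection{Preliminaries}

Logarithms are natural, and all random variables take finitely many values. We write $Y\sim Y'$ if $Y$ and $Y'$ have the same distribution, and $\H(Y)$ for the entropy of $Y$. We freely use the chain rule, subadditivity, the fact that $\H(Y)$ is at most the logarithm of the number of values of $Y$, and the inequalities
$$\H(Y\mid Z)-\H(Z')\le\H(Y\mid Z,Z')\le\H(Y\mid Z)\;.$$

Fix disjoint sets $V_1,\ldots,V_m$ of size $N\ge2$ and an even integer $s\ge2$. An \emph{array} is a family $X=(X_{i,b})_{i\in[m],\,b\in[s]}$ with $X_{i,b}\in V_i$, where repetitions are allowed. We write $X_i=(X_{i,1},\ldots,X_{i,s})$ for its $i$th \emph{row}, and $X_{-i}$ for the list of all other rows. An index vector $a\in[s]^m$ determines the \emph{transversal}
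$$X[a]=(X_{1,a_1},\ldots,X_{m,a_m})\;.$$
For $f\sub[m]$ we write $a_f$ for the restriction of $a$ to $f$.

Throughout, $\ba$ denotes a uniformly random element of $[s]^m$. It is independent of every random variable that is not explicitly defined in terms of it. Since $\ba$ takes each value with positive probability, we have the following.

\begin{fact}\label{fact:all}
Let $X$ be a random array and $W$ a random variable. If $(X[\ba],W)$ has some property with probability $1$, then with probability $1$ the pair $(X[a],W)$ has this property for all $a\in[s]^m$.
\end{fact}

\subsection{Potential function}

The \emph{potential} of a random array $X$ is
$$\Phi(X)=ms\log N-\H(X)\;.$$
It is nonnegative, and it vanishes when $X$ is uniformly distributed. Call an array \emph{degenerate} if some row has fewer than $s/2$ distinct entries. The only purpose of keeping the potential small is to rule out such arrays.

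\begin{claim}\label{claim:distinct}
If $N\ge(ms)^4$ then every random array $X$ satisfies
$$\Pr[X\text{ is degenerate}]\le\frac{4(\Phi(X)+1)}{s\log N}\;.$$
\end{claim}
\begin{proof}
A row with at most $s/2$ distinct entries is specified by a list of $s/2$ vertices together with a position in this list for each entry. Hence the number of degenerate arrays is at most
$$m\cdot N^{s/2}s^s\cdot N^{(m-1)s}\le(ms)^sN^{ms-s/2}\le N^{ms-s/4}\;.$$
Let $q$ be the probability in the statement. Conditioning on whether $X$ is degenerate gives
$$\H(X)\le\log2+q(ms-s/4)\log N+(1-q)ms\log N\;,$$
that is, $q\cdot(s/4)\log N\le\Phi(X)+\log2$.
\end{proof}

\subsection{Perturbation lemma}

Let $\F$ be a family of subsets of $[m]$. A \emph{labeling} is a family $\lambda=(\lambda_f)_{f\in\F}$ of functions $\lambda_f:[s]^f\to\Sigma_f$, where each $\Sigma_f$ is a finite set. We allow $f=\emptyset$, in which case $\lambda_f$ is a single symbol. Put $\lambda[a]=(\lambda_f(a_f))_{f\in\F}$. The \emph{cost} of a random labeling is
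$$\cost(\lambda)=\sum_{f\in\F}s^{|f|}\,\H\big(\lambda_f(\ba_f)\big)\;.$$
Note that it depends only on the distribution of $\lambda[\ba]$.

\begin{lemma}[Perturbation lemma]\label{lemma:perturb}
Let $X$ be a random array and $\lambda$ a random labeling, with an arbitrary joint distribution. Then there are a random array $X'$ and a random element $\sigma\in\prod_{f\in\F}\Sigma_f$, both independent of $\ba$, such that:
\begin{enumerate}
\item $(X'[\ba],\sigma)\sim(X[\ba],\lambda[\ba])$.
\item $\Phi(X')\le\Phi(X)+m\cdot\cost(\lambda)$.
\end{enumerate}
\end{lemma}

Thus all transversals of $X'$ carry the same labels, while a single random transversal cannot detect the change.

\begin{proof}
Call a random labeling \emph{flat in direction $i$} if, with probability $1$, $\lambda[a]$ does not depend on $a_i$. Fix $i\in[m]$. We construct a random pair $(X',\lambda')$ such that
\begin{enumerate}
\item[(a)] $(X'[\ba],\lambda'[\ba])\sim(X[\ba],\lambda[\ba])$,
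\item[(b)] $\lambda'$ is flat in direction $i$ and in every direction in which $\lambda$ is flat, and
\item[(c)] $\H(X')\ge\H(X)-\cost(\lambda)$.
\end{enumerate}
By~(a), the cost is unchanged. Hence, applying this construction for $i=1,\ldots,m$ in turn proves the lemma, with $\sigma$ the constant value of the final labeling.

Let $R$ consist of $X_{-i}$ and the functions $\lambda_f$ with $i\notin f$. For $b\in[s]$, let $\Pi_b$ consist of the functions on $[s]^{f\sm\{i\}}$, one for each $f\in\F$ containing $i$, obtained from $\lambda_f$ by fixing its $i$th argument to be $b$. Let $\beta\in[s]$ be uniform and independent of everything else.

Sample $(R',\Pi')\sim(R,\Pi_\beta)$. Given $(R',\Pi')$, sample $Y_1,\ldots,Y_s$ independently, each according to the distribution of $X_{i,\beta}$ conditioned on $(R,\Pi_\beta)=(R',\Pi')$. The $i$th row of $X'$ is $Y=(Y_1,\ldots,Y_s)$. The other rows of $X'$, and the functions $\lambda'_f$ with $i\notin f$, are read from $R'$. For $f\ni i$, the function $\lambda'_f$ ignores its $i$th argument and is read from $\Pi'$.

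By construction,
\begin{equation}\label{eq:same}
(R',Y_b,\Pi')\sim(R,X_{i,\beta},\Pi_\beta)\qquad\text{for every }b\in[s]\;.
\end{equation}
The pair $(X[\ba],\lambda[\ba])$ is a function of $(R,X_{i,\ba_i},\Pi_{\ba_i})$ and of the remaining coordinates of $\ba$. The pair $(X'[\ba],\lambda'[\ba])$ is the same function of $(R',Y_{\ba_i},\Pi')$ and of those coordinates. So~(\ref{eq:same}) implies~(a). Clearly $\lambda'$ is flat in direction $i$. If $\lambda$ is flat in direction $j\ne i$, then with probability $1$ none of the functions in $(R,\Pi_\beta)$ depends on its $j$th argument, and the same holds for $(R',\Pi')$. This proves~(b).

It remains to prove~(c). As the $Y_b$ are conditionally independent,
\begin{align}
\H(X')&\ge\H(X'_{-i})+\H(Y\mid R',\Pi')
=\H(X_{-i})+s\,\H(X_{i,\beta}\mid R,\Pi_\beta)\nonumber\\
&\ge\H(X_{-i})+s\,\H(X_{i,\beta}\mid R)-s\,\H(\Pi_\beta)\;.\label{eq:ent1}
\end{align}
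Conditioning on $\beta$ and using subadditivity, we get
\begin{equation}\label{eq:ent2}
s\,\H(X_{i,\beta}\mid R)\ge\sum_{b=1}^s\H(X_{i,b}\mid R)\ge\H(X_i\mid R)\ge\H(X_i\mid X_{-i})-\sum_{f\not\ni i}\H(\lambda_f)\;.
\end{equation}
Together, (\ref{eq:ent1}) and~(\ref{eq:ent2}) give
\begin{equation}\label{eq:ent3}
\H(X')\ge\H(X)-\sum_{f\not\ni i}\H(\lambda_f)-s\,\H(\Pi_\beta)\;.
\end{equation}
We bound both error terms by subadditivity. For every $f\in\F$,
$$\H(\lambda_f)\le\sum_{c\in[s]^f}\H(\lambda_f(c))=s^{|f|}\,\H(\lambda_f(\ba_f)\mid\ba_f)\le s^{|f|}\,\H(\lambda_f(\ba_f))\;.$$
Similarly,
$$\H(\Pi_\beta)\le\sum_{f\ni i}s^{|f|-1}\,\H\big(\lambda_f(\ba_f)\mid\ba_{f\sm\{i\}}\big)\le\sum_{f\ni i}s^{|f|-1}\,\H(\lambda_f(\ba_f))\;.$$
Substituting these bounds into~(\ref{eq:ent3}) gives~(c).
\end{proof}

\section{Lower Bound for Almost Homogeneous Sets}\label{sec:A}

Here we prove Theorem~\ref{theo:A}. We give an overview, state the main lemma and deduce the theorem from it. The lemma itself is proved in Subsection~\ref{subsec:iter}.

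\subsection{Proof overview}

Start with a uniformly random array and try to embed $F$ one vertex at a time. At each stage, we want every transversal of the array to be a valid continuation of the vertices embedded so far. Two situations can arise. In the first, a random candidate for the next vertex has the right link on a noticeable fraction of the transversals. In the second, the requirement on some $k$-set almost always fails on a noticeable set of transversals.

In both situations the relevant set of transversals is described by labels on $(k-1)$-sets. So, at a price of $O(s^{k-1})$ plus the cost of recording the embedded vertices, the perturbation lemma moves the entire array either into this set or out of it. If we land inside, we have extended the embedding or found $k$ rows that are almost homogeneous. If we land outside, we still have an array to which the same argument applies, and we try again. The embedding can never be completed, so we eventually find almost homogeneous rows.

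For fixed $\e$ the number of attempts is bounded, and the final potential is $O(s^{k-1}+\log N)$. By Claim~\ref{claim:distinct} we can then afford $s^{k-2}=\Theta(\log N)$.

\subsection{The main lemma}

To treat induced and non-induced copies together, we use the following notion. A \emph{pattern} on $[h]$ is a pair $(\E,\varphi)$, where $\E$ is a nonempty family of $k$-subsets of $[h]$ and $\varphi:\E\to\{0,1\}$. It has \emph{width at most $d$} if every $i\in[h]$ is the minimum of at most $d$ members of $\E$.

Let $G$ be a $k$-graph, and let $\chi$ be the indicator function of its edge set. A tuple $(v_1,\ldots,v_h)$ of distinct vertices \emph{agrees} on $e\in\E$ if $\chi(\{v_i:i\in e\})=\varphi(e)$. We say that $G$ \emph{avoids} the pattern if no such tuple agrees on every member of $\E$. For example, having no induced copy of a $k$-graph $F$ on $[h]$ means avoiding the pattern with $\E=\binom{[h]}{k}$ and $\varphi$ the indicator function of $E(F)$. We call it the \emph{induced pattern} of $F$. It has width at most $\binom{h-1}{k-1}$.

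For $I\in\binom{[m]}{h}$, let $(\E_I,\varphi_I)$ be the image of the pattern under the increasing bijection $[h]\to I$. When we say that a transversal agrees on a member of $\E_I$, we mean agreement with $\varphi_I$.

\begin{lemma}\label{lemma:main}
Let $3\le k\le h\le m$. There is $C=C(m)$ such that the following holds. Let $G$ be a $k$-graph that avoids a pattern on $[h]$ of width at most $d$. Let $V_1,\ldots,V_m\sub V(G)$ be disjoint sets of size $N\ge2$, let $s\ge2$ be even and let $0<\rho\le1/2$. Then there are a random array $X$ and random sets $e_I\in\E_I$, one for each $I\in\binom{[m]}{h}$, such that:
\begin{enumerate}
\item $\Pr\big[X[\ba]\text{ agrees on }e_I\big]\le2\rho$ for every $I$.
\item $\Phi(X)\le C\rho^{-d}\log(1/\rho)\cdot(s^{k-1}+\log N)$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem~\ref{theo:A}}

\begin{proof}[Proof of Theorem~\ref{theo:A}]
Assume, as we may, that $\e<1/2$. Let $V(F)=[h]$, and let $G$ be an $n$-vertex $k$-graph with no induced copy of $F$, where $n$ is large. Put $\ell=\max\{h,\lceil k^2/\e\rceil\}$. By Ramsey's theorem, there is $m$ such that every $3$-coloring of $\binom{[m]}{k}$ has a monochromatic set of size $\ell$. Put
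$$N=\lfloor n/m\rfloor,\qquad\eta=2^{-k-1}\e,\qquad\rho=2^{-m-3}\eta,\qquad s=2\big\lfloor c_0(\log N)^{1/(k-2)}\big\rfloor\;,$$
where $c_0>0$ is a small constant to be chosen. Take any disjoint sets $V_1,\ldots,V_m\sub V(G)$ of size $N$, and apply Lemma~\ref{lemma:main} to the induced pattern of $F$.

We obtain $\Phi(X)\le C_1(s^{k-1}+\log N)$, where $C_1$ depends only on $F$ and $\e$. For large $n$ we have $N\ge(ms)^4$, so Claim~\ref{claim:distinct} gives
$$\Pr[X\text{ is degenerate}]\le4C_1(2c_0)^{k-2}+\frac{4C_1+4}{s}\le\frac12\;,$$
provided $c_0$ is small enough and $n$ is large enough.

Let $q_I$ be the fraction of $a\in[s]^m$ for which $X[a]$ agrees on $e_I$. Then $\Ex\sum_Iq_I\le2^m\cdot2\rho=\eta/4$. By Markov's inequality, with probability at least $3/4$ we have $q_I\le\eta$ for all $I$. Fix an outcome in which this holds and $X$ is not degenerate.

In each row $i$ choose $s/2$ positions with distinct entries, and let $S_i\sub V_i$ be the set of these entries. Agreement on $e_I$ depends only on the $k$ indices $a_{e_I}$. Hence at most a $2^k\eta=\e/2$ fraction of the tuples in $\prod_{i\in e_I}S_i$ agree on $e_I$.

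Color $e\in\binom{[m]}{k}$ \emph{sparse} if the fraction of edges in $\prod_{i\in e}S_i$ is at most $\e/2$, \emph{dense} if it is at least $1-\e/2$, and \emph{mixed} otherwise. We have just shown that every $h$-subset of $[m]$ contains a $k$-set that is not mixed. Let $J\sub[m]$ be a monochromatic set of size $\ell$. As $\ell\ge h$, its color is sparse or dense.

Put $S=\bigcup_{i\in J}S_i$. The fraction of $k$-subsets of $S$ that are not crossing is at most $\binom k2/\ell\le\e/2$. Therefore $S$ is $\e$-homogeneous, and $|S|=\ell s/2=\Omega((\log n)^{1/(k-2)})$.
\end{proof}

\subsection{The iterative argument}\label{subsec:iter}

We now prove Lemma~\ref{lemma:main}, keeping its notation. In this subsection, constants implicit in $O(\cdot)$ depend only on $m$. We first deal with a single set $I$. After renaming the rows, we may take $I=[h]$.

The progress of the iteration is recorded by a \emph{status}, which is either a tuple $(u_1,\ldots,u_j)\in V_1\times\cdots\times V_j$ with $0\le j\le h$, or a member of $\E$. A tuple represents a partial embedding. A member of $\E$ means that the search has ended with this $k$-set as its output. The logarithm of the number of statuses is $O(\log N)$.

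\begin{definition}\label{def:valid}
A random array $X$ and a random status $W$ form a \emph{valid} pair if:
\begin{enumerate}
\item[(V1)] With probability $1$, if $W=(u_1,\ldots,u_j)$ then for every $a\in[s]^m$ the tuple
$$(u_1,\ldots,u_j,X_{j+1,a_{j+1}},\ldots,X_{h,a_h})$$
agrees on every $e\in\E$ with $\min e\le j$.
\item[(V2)] $\Pr\big[W\in\E\text{ and }X[\ba]\text{ agrees on }W\big]\le\rho\cdot\Pr[W\in\E]$.
\end{enumerate}
\end{definition}

Every $e\in\E$ has $\min e\le h-k+1$, and $G$ avoids the pattern. So in a valid pair, with probability $1$, the status is not a tuple of length more than $h-k$. Put $\psi(W)=h-j$ if $W$ is a tuple of length $j$, and $\psi(W)=0$ if $W\in\E$. Every valid pair then satisfies
\begin{equation}\label{eq:psi}
\Pr[W\notin\E]\le\Ex\,\psi(W)\le h\cdot\Pr[W\notin\E]\;.
\end{equation}

The next claim describes one round of the iteration. The variable $Z$ will hold the outputs for the sets $I$ that were treated earlier.

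\begin{claim}\label{claim:round}
Let $(X,W)$ be a valid pair, and let $Z$ be a random variable on the same probability space with $\H(Z)\le m2^m$. Then there are a valid pair $(X',W')$ and a random variable $Z'$ such that:
\begin{enumerate}
\item $(X'[\ba],Z')\sim(X[\ba],Z)$.
\item $\Ex\,\psi(W')\le(1-\rho^d/h)\,\Ex\,\psi(W)$.
\item $\Phi(X')\le\Phi(X)+O(s^{k-1}+\log N)$.
\end{enumerate}
\end{claim}

\begin{proof}
Given the outcome of $(X,W)$, and using fresh randomness, we define a \emph{proposed} status $P$ and functions $\lambda_f:[s]^f\to\{0,1\}$ for $f\in\binom{[h]}{k-1}$. Any $\lambda_f$ that is not specified below is identically $1$. Let $\mathcal A$ be the event that $\lambda_f(\ba_f)=1$ for all these $f$.

If $W\in\E$, put $P=W$. Otherwise $W=(u_1,\ldots,u_j)$ with $j\le h-k$. Let $e_1,\ldots,e_r$, where $0\le r\le d$, be the members of $\E$ whose minimum is $j+1$, in some fixed order. For $0\le t\le r$, let $p_t$ be the fraction of $a\in[s]^m$ for which $X[a]$ agrees on all of $e_1,\ldots,e_t$. Note that $p_0=1$. There are two cases.

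\paragraph{Case 1: $p_t\ge\rho^t$ for all $t\le r$.}
Choose $b\in[s]$ uniformly at random, and put $u_{j+1}=X_{j+1,b}$ and $P=(u_1,\ldots,u_{j+1})$. For each $1\le t\le r$ and $f=e_t\sm\{j+1\}$, let $\lambda_f(a_f)=1$ if and only if
$$\chi\big(\{u_{j+1}\}\cup\{X_{i,a_i}:i\in f\}\big)=\varphi(e_t)\;.$$
The vector obtained from $\ba$ by replacing $\ba_{j+1}$ with $b$ is uniform. Hence
\begin{equation}\label{eq:case1}
\Pr[\mathcal A\mid X,W]=p_r\ge\rho^d\;.
\end{equation}
Moreover, on $\mathcal A$ the tuple
\begin{equation}\label{eq:extended}
(u_1,\ldots,u_{j+1},X_{j+2,\ba_{j+2}},\ldots,X_{h,\ba_h})
\end{equation}
agrees on every $e\in\E$ with $\min e\le j+1$. For $\min e=j+1$ this is the definition of the labels. For $\min e\le j$ it follows from~(V1), applied to $\ba$ with $\ba_{j+1}$ replaced by $b$.

\paragraph{Case 2: $p_t<\rho^t$ for some $t\le r$.}
Take the least such $t$. Then $t\ge1$, $p_{t-1}\ge\rho^{t-1}$ and $p_t<\rho\,p_{t-1}$. Put $P=e_t$, and choose $b\in[s]^{[m]\sm e_t}$ uniformly at random. For $a\in[s]^m$, let $a^b$ be the vector that equals $a$ on $e_t$ and equals $b$ elsewhere.

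For each $i<t$, the set $e_i\cap e_t$ is a proper subset of $e_t$, so we can fix a $(k-1)$-set $f_i$ with $e_i\cap e_t\sub f_i\sub e_t$. Given $X$ and $b$, whether $X[a^b]$ agrees on $e_i$ depends only on $a_{f_i}$. For each $(k-1)$-set $f\sub e_t$ we may therefore define $\lambda_f(a_f)$ to be $1$ if and only if $X[a^b]$ agrees on every $e_i$ with $i<t$ and $f_i=f$.

Thus $\mathcal A$ is the event that $X[\ba^b]$ agrees on all of $e_1,\ldots,e_{t-1}$. The vector $\ba^b$ is uniform, and $X[\ba]$ agrees on $e_t$ exactly when $X[\ba^b]$ does. Hence
\begin{equation}\label{eq:case2a}
\Pr[\mathcal A\mid X,W]=p_{t-1}\ge\rho^d
\end{equation}
and
\begin{equation}\label{eq:case2b}
\Pr\big[\mathcal A\text{ and }X[\ba]\text{ agrees on }P\mid X,W\big]=p_t\le\rho\cdot\Pr[\mathcal A\mid X,W]\;.
\end{equation}

\paragraph{Applying the perturbation.}
Add the label $\lambda_\emptyset=(Z,W,P)$, which has entropy $O(\log N)$. Then $\cost(\lambda)=O(s^{k-1}+\log N)$. Let $W^*=P$ if $\mathcal A$ holds, and $W^*=W$ otherwise. Both $W^*$ and $Z$ are functions of $\lambda[\ba]$. Let $X'$ and $\sigma$ be given by Lemma~\ref{lemma:perturb}, and let $W'$ and $Z'$ be the same functions of $\sigma$. Then Item~3 holds, the variables $X',W',Z'$ are independent of $\ba$, and
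\begin{equation}\label{eq:transfer}
(X'[\ba],W',Z')\sim(X[\ba],W^*,Z)\;.
\end{equation}
In particular, Item~1 holds.

We next check that $(X',W')$ is valid. With probability $1$, if $W^*$ is a tuple then it has the property in~(V1) for the index vector $\ba$. Indeed, if $W^*=W$ this follows from the validity of $(X,W)$, and otherwise it is what we proved about~(\ref{eq:extended}). This is a property of the pair $(X[\ba],W^*)$, so~(V1) for $(X',W')$ follows from~(\ref{eq:transfer}) and Fact~\ref{fact:all}.

As for~(V2), the event $W^*\in\E$ is the disjoint union of two events. The first is $W\in\E$, on which $W^*=W$. The second is that Case~2 and $\mathcal A$ both occur, on which $W^*=P$. Adding~(V2) for $(X,W)$ to the average of~(\ref{eq:case2b}) over Case~2 gives
$$\Pr\big[W^*\in\E\text{ and }X[\ba]\text{ agrees on }W^*\big]\le\rho\cdot\Pr[W^*\in\E]\;.$$
By~(\ref{eq:transfer}), this is~(V2) for $(X',W')$.

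Finally, we always have $\psi(W^*)\le\psi(W)$, and $\psi(W^*)\le\psi(W)-1$ if $W\notin\E$ and $\mathcal A$ holds. By~(\ref{eq:case1}), (\ref{eq:case2a}) and~(\ref{eq:psi}),
$$\Ex\,\psi(W')=\Ex\,\psi(W^*)\le\Ex\,\psi(W)-\rho^d\,\Pr[W\notin\E]\le(1-\rho^d/h)\,\Ex\,\psi(W)\;,$$
which is Item~2.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:main}]
Start with a uniformly random array, which has potential $0$, and treat the sets $I\in\binom{[m]}{h}$ one after another. When we reach $I$, let $Z$ be the list of the sets $e_{I'}$ constructed so far. It has at most $2^m$ entries, each a subset of $[m]$, so $\H(Z)\le m2^m$. The current array together with the empty tuple is a valid pair. Apply Claim~\ref{claim:round} to it
$$T=\big\lceil h\rho^{-d}\log(h/\rho)\big\rceil=O\big(\rho^{-d}\log(1/\rho)\big)$$
times in succession. By~(\ref{eq:psi}), the resulting valid pair $(X,W)$ satisfies
$$\Pr[W\notin\E_I]\le h(1-\rho^d/h)^T\le\rho\;.$$
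Put $e_I=W$ if $W\in\E_I$, and let $e_I$ be a fixed member of $\E_I$ otherwise. By~(V2), the probability that $X[\ba]$ agrees on $e_I$ is at most $2\rho$.

By Item~1 of Claim~\ref{claim:round}, later rounds do not change the joint distribution of $X[\ba]$ and $e_I$, so this bound still holds at the end. There are at most $2^mT$ rounds in all, and each adds $O(s^{k-1}+\log N)$ to the potential. This proves the lemma.
\end{proof}

\section{Homogeneous Tuples via a Sparse Perturbation}\label{sec:B}

Theorems~\ref{theo:B} and~\ref{theo:Ramsey} are both consequences of the following statement about patterns, which we prove in Subsection~\ref{subsec:exact}.

\begin{theo}\label{theo:exact}
Let $3\le k\le h\le m$, and fix a pattern on $[h]$ of width at most $d$. There is $C>0$ such that the following holds for all large enough $t$. Let $G$ be an $n$-vertex $k$-graph that avoids the pattern, where
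$$\log n\ge Ct^{k-1-\frac1{d+1}}\log t\;.$$
Then there are disjoint sets $S_1,\ldots,S_m\sub V(G)$ of size $t$ such that, for every $I\in\binom{[m]}{h}$, there is $e\in\E_I$ for which $\chi$ is identically $1-\varphi_I(e)$ on $\prod_{i\in e}S_i$.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{theo:B}]
We may assume that $\ell\ge h$. Choose $m$ so that every $3$-coloring of $\binom{[m]}{k}$ has a monochromatic set of size $\ell$. Put $\alpha=k-1-\frac1{d+1}$ and $t=\lfloor c(\log n/\log\log n)^{1/\alpha}\rfloor$. As $\alpha\ge1$, for $c\le1$ we have $t^\alpha\log t\le c^\alpha\log n$. So, for small enough $c$, Theorem~\ref{theo:exact} applies to the induced pattern of $F$.

Color $e\in\binom{[m]}{k}$ according to whether $\prod_{i\in e}S_i$ consists only of edges, only of non-edges, or contains both. No $h$-set is monochromatic in the third color. Hence a monochromatic $\ell$-set gives a homogeneous $\ell$-tuple of sets of size $t$.
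\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:Ramsey}]
Identify $V(F)$ with $[h]$ using an order that witnesses $d$-degeneracy. A $k$-graph $G$ with no copy of $F$ avoids the pattern given by $\E=E(F)$ and $\varphi\equiv1$, which has width at most $d$. Assume that $\ell\ge h$, choose $m$ as above and apply Theorem~\ref{theo:exact}. Color $e\in\binom{[m]}{k}$ according to whether or not $\prod_{i\in e}S_i$ contains an edge. Every $h$-set contains a $k$-set for which it does not. So a monochromatic $\ell$-set gives a copy of $K_\ell^{(k)}[t]$ in the complement of $G$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:exact}}\label{subsec:exact}

\begin{proof}[Proof of Theorem~\ref{theo:exact}]
Constants implicit in $O(\cdot)$ depend only on $m$. Put
$$s=2t,\qquad\rho=s^{-1/(d+1)},\qquad\theta=2^{m+1}\rho,\qquad N=\lfloor n/m\rfloor\;.$$
For large $t$ we have $\theta\le1/4$. We also have $N\ge(ms)^4$, since $k-1-\frac{1}{d+1}\ge\frac32$. Choose disjoint sets $V_1,\ldots,V_m\sub V(G)$ of size $N$, and let $X$ and $(e_I)_I$ be given by Lemma~\ref{lemma:main}. Then
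\begin{equation}\label{eq:first}
\Phi(X)=O\big(s^{d/(d+1)}\log s\cdot(s^{k-1}+\log N)\big)\;.
\end{equation}

We now label the exceptional $k$-sets. Let $\lambda_\emptyset=(e_I)_I$. For $f\in\binom{[m]}{k}$, let $\lambda_f(a_f)=1$ if there is $I$ with $e_I=f$ and $\chi(\{X_{i,a_i}:i\in f\})=\varphi_I(f)$, and let $\lambda_f(a_f)=0$ otherwise. By Item~1 of Lemma~\ref{lemma:main} and the union bound,
\begin{equation}\label{eq:sparse}
\Pr\Big[\lambda_f(\ba_f)=1\text{ for some }f\in\tbinom{[m]}{k}\Big]\le\theta\;.
\end{equation}
A bit that equals $1$ with probability at most $\theta\le1/4$ has entropy at most $2\theta\log(1/\theta)$. Therefore
\begin{equation}\label{eq:second}
\cost(\lambda)=O\big(1+s^k\rho\log s\big)=O\big(s^{d/(d+1)}\log s\cdot s^{k-1}\big)\;.
\end{equation}

Let $X'$ and $\sigma$ be given by Lemma~\ref{lemma:perturb}, and write $\sigma_\emptyset=(e'_I)_I$. By~(\ref{eq:first}), (\ref{eq:second}) and Claim~\ref{claim:distinct},
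$$\Pr[X'\text{ is degenerate}]=O\bigg(\frac{s^{k-1-\frac1{d+1}}\log s}{\log N}+\frac{\log s}{s^{1/(d+1)}}\bigg)\;.$$
This is at most $1/2$ if the constant $C$ in the statement is large enough and $t$ is large enough.

The rule defining $\lambda_f(\ba_f)$ is a relation between $X[\ba]$ and $\lambda[\ba]$. By Item~1 of Lemma~\ref{lemma:perturb} and Fact~\ref{fact:all}, the following therefore holds with probability $1$, for all $a\in[s]^m$ and all $I$:
\begin{equation}\label{eq:relation}
\text{if $X'[a]$ agrees on $e'_I$, then $\sigma_{e'_I}=1$.}
\end{equation}
Moreover, by~(\ref{eq:sparse}), with probability at least $3/4$ we have $\sigma_f=0$ for all $f\in\binom{[m]}{k}$. Fix an outcome in which this holds, (\ref{eq:relation}) holds and $X'$ is not degenerate. Then, for every $I$, no transversal of $X'$ agrees on $e'_I$. Taking $S_i$ to be any $t$ distinct entries of the row $X'_i$ completes the proof.
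\end{proof}

\section{Upper Bound}\label{sec:UB}

\begin{proof}[Proof of Proposition~\ref{prop:UB}]
Let $\Gamma$ be a uniformly random $(k-1)$-graph on $[n]$. Let the edges of $G$ be the $k$-sets that contain an odd number of edges of $\Gamma$. Inside a set of $k+1$ vertices, each $(k-1)$-set lies in exactly two $k$-sets. Hence any $k+1$ vertices span an even number of edges of $G$, and $G$ has no induced copy of $F$.

Fix a vertex $x$, and expose the edges of $\Gamma$ that contain $x$. For a $(k-1)$-set $f$ avoiding $x$, the value $\chi(f\cup\{x\})$ then equals the indicator of $f\in\Gamma$ plus a known constant, modulo $2$. So these values are independent uniform bits. Put $t=\lceil C(\log n)^{1/(k-2)}\rceil$, where $C=C(k,\e)$ is large.

Let $S$ be a $t$-set and let $x\in S$. By Hoeffding's inequality, the probability that the fraction of edges among the $k$-subsets of $S$ containing $x$ is not strictly between $\e$ and $1-\e$ is at most
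$$2\exp\Big(-2\big(\tfrac12-\e\big)^2\tbinom{t-1}{k-1}\Big)\;.$$
There are at most $tn^t$ choices of $S$ and $x$. So for large enough $C$, with probability $1-o(1)$ this happens for none of them. By averaging, every set of at least $t$ vertices then has density strictly between $\e$ and $1-\e$.

Next let $S_1,\ldots,S_k$ be disjoint $t$-sets. Considering only the crossing $k$-sets through one vertex of $S_1$, we see that this tuple is homogeneous with probability at most $2\cdot2^{-t^{k-1}}$. There are at most $n^{kt}$ such tuples, so for large enough $C$, with probability $1-o(1)$ none of them is homogeneous. In that case there is no homogeneous $\ell$-tuple of $t$-sets either. Hence $A(n,F,\e)<t$ and $B(n,F,\ell)<t$ for all large $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AST} M.~Amir, A.~Shapira and M.~Tyomkyn, Two Erd\H{o}s--Hajnal functions in hypergraphs, J. Combin. Theory Ser. B (2020).

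\bibitem{CFS-mono} D.~Conlon, J.~Fox and B.~Sudakov, Large almost monochromatic subsets in hypergraphs, Israel J. Math. 181 (2011), 423--432.

\bibitem{CFS-EH} D.~Conlon, J.~Fox and B.~Sudakov, Erd\H{o}s--Hajnal-type theorems in hypergraphs, J. Combin. Theory Ser. B 102 (2012), 1142--1154.

\bibitem{Erdos} P.~Erd\H{o}s, On extremal problems of graphs and generalized graphs, Israel J. Math. 2 (1964), 183--190.

\bibitem{EH} P.~Erd\H{o}s and A.~Hajnal, Ramsey-type theorems, Discrete Appl. Math. 25 (1989), 37--52.

\bibitem{EHP} P.~Erd\H{o}s, A.~Hajnal and J.~Pach, A Ramsey-type theorem for bipartite graphs, Geombinatorics 10 (2000), 64--68.

\bibitem{Fox} J.~Fox, A new proof of the graph removal lemma, Ann. of Math. 174 (2011), 561--579.

\bibitem{FWZ} J.~Fox, Y.~Wigderson and Y.~Zhou, Finding blowups one vertex at a time, arXiv:2605.23301 (2026).

\bibitem{GHW} A.~Gir\~ao, Z.~Hunter and Y.~Wigderson, Blowups of triangle-free graphs, Adv. Comb. (2025), Paper No.~10.

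\bibitem{KR} S.~Kopparty and B.~Rossman, The homomorphism domination exponent, European J. Combin. 32 (2011), 1097--1114.

\bibitem{MS} G.~Moshkovitz and A.~Shapira, A sparse regular approximation lemma, Trans. Amer. Math. Soc. 371 (2019), 6779--6814.

\bibitem{Mubayi} D.~Mubayi, Large blow-ups of uniform hypergraphs, arXiv:2611.33108 (2026).

\bibitem{Nikiforov} V.~Nikiforov, Graphs with many $r$-cliques have large complete $r$-partite subgraphs, Bull. Lond. Math. Soc. 40 (2008), 23--25.

\bibitem{Rodl} V.~R\"odl, On universality of graphs with uniformly distributed edges, Discrete Math. 59 (1986), 125--134.

\bibitem{RS} V.~R\"odl and M.~Schacht, Complete partite subgraphs in dense hypergraphs, Random Structures Algorithms 41 (2012), 557--573.

\bibitem{Zykov} A.~A.~Zykov, On some properties of linear complexes, Mat. Sbornik 24 (1949), 163--188.

\end{thebibliography}

\end{document}
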